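# Unitary completion over Laurent polynomial rings: compactly supported wavelets and Wannier bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compactly supported orthonormal dyadic scaling function on $\mathbb R^d$ has $2^d-1$ associated compactly supported orthonormal wavelets, for every $d$. In the plane, the analogous result holds for every dilation matrix. We also show that every finite-range periodic projector on $\mathbb Z^2$ has a compactly supported orthonormal Wannier basis. On $\mathbb Z^3$ and $\mathbb Z^4$ this holds after adding trivial bands. On $\mathbb Z^d$ with $d\ge5$ it fails even then, and we compute the obstruction group.

## 1. Introduction

Let $R=\mathbb C[z_1^{\pm1},\dots,z_d^{\pm1}]$, with the involution $p^*$ that is complex conjugation on the torus $\mathbb T^d$. For matrices, $*$ includes transposition, and $X>0$ means positive definite at every point of $\mathbb T^d$. Put $U_n(R)=\{U\in M_n(R):U^*U=I\}$. A *unit vector* is a column $v\in R^n$ with $v^*v=1$.

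We study two open problems.

**The unitary extension problem.** Is every unit vector a column of a matrix in $U_n(R)$? This is the step needed to pass from a compactly supported orthonormal scaling function to compactly supported orthonormal wavelets. It is raised by Packer and Rieffel [PR] and recorded as open by Skopina [Sk].

**The compact Wannier problem.** A *strictly local projector* is a matrix $P=P^*=P^2\in M_n(R)$. A *compact Wannier basis* for $P$ is a matrix $S$ over $R$ with $S^*S=I$ and $SS^*=P$. The lattice translates of its columns then form a finitely supported orthonormal basis of the range of $P$. Does such a basis always exist? Sathe, Harper and Roy [SHR] leave this open for $d>1$.

### Previous results

Unitary extension is known for $d=1$ (see Lawton, Lee and Shen [LLS]). Explicit formulas handle $n=2$, vectors with a zero entry [Sk], and symmetric dyadic scaling functions with $d\le3$ [RS].

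The general multivariate results relax the conclusion:

- Smooth unitary completions exist when $d<2n-1$ (Gröchenig; see [PR]), but they lose compact support.
- The Quillen–Suslin theorem gives polynomial completions, but they need not be unitary.
- Lai's construction [La] uses more than $n-1$ generators.

Compact Wannier bases are known for $d=1$ and for nearest-neighbour projectors, allowing larger unit cells [SHR]. They are also known in rank one (see [Ho]). Read [Re] treats non-orthogonal compactly supported functions.

In two variables, Dritschel, Klep, McCullough and Volčič [DKMV] factor every positive semidefinite matrix as $G^*G$ with $G$ rectangular. Our problems require a square factor.

### New results

Put
$$r_1=r_2=1,\qquad r_d=2^{d-1}+\left\lceil\tfrac{d+3}{2}\right\rceil\quad(d\ge3).$$
Thus $r_3=7$, $r_4=12$, and always $r_d\le2^d-1$.

**Theorem A.** Let $S\in R^{n\times j}$ satisfy $S^*S=I$. If $n-j\ge r_d$, then $S$ extends to a matrix in $U_n(R)$.

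**Corollary.** Let $\varphi\in L^2(\mathbb R^d)$ be a compactly supported orthonormal scaling function of a multiresolution analysis with dilation matrix $M$. If $n=|\det M|>r_d$, there are $n-1$ associated orthonormal wavelets that are finite linear combinations of the functions $\varphi(M\cdot-\alpha)$, $\alpha\in\mathbb Z^d$. This covers $M=2I$ in every dimension and every $M$ in dimension two.

**Theorem B.** Let $d\le2$. Every $H\in GL_r(R)$ with $H=H^*>0$ equals $G^*G$ for some $G\in GL_r(R)$. If $H$ has real coefficients, so may $G$. Consequently every strictly local projector on $\mathbb Z^2$ has a compact Wannier basis.

**Theorem C.** Strictly local projectors on $\mathbb Z^d$ have an invariant, additive under direct sums,
$$\iota(P)\in\mathcal G_d=\bigoplus_{q\ge2}(\mathbb Z/2^{q-1})^{\binom d{2q+1}},$$
with the following properties.

1. Every element of $\mathcal G_d$ occurs.
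2. $\iota(P)=0$ if and only if $P\oplus I_a$ has a compact Wannier basis for some $a$.
3. If $\operatorname{rank}P\ge r_d$, then $P$ has a compact Wannier basis if and only if $\iota(P)=0$.

The group $\mathcal G_d$ vanishes exactly when $d\le4$, and $\mathcal G_5=\mathbb Z/2$.

We do not settle the extension problem for $d\ge3$ and $3\le n\le r_d$. For $d\ge3$ our wavelets may be complex valued. We give no bounds on the supports.

### Method

Our results have a parallel in Becker, Tao and Yang's work on fragile topology [BTY]. They use the involution $u(x)\mapsto\overline{u(-x)}$ to pass to a real bundle and view Wannier bases as orthogonal splittings. They then show that an obstruction present in low rank disappears in higher rank.

On finitely supported sequences, their involution is our $*$. We work over its fixed ring
$$A=\{p\in R:p=p^*\},\qquad R=A\oplus iA,$$
and apply general position in the real module $A^{2m}=R^m$. This solves our equations modulo a polynomial. The main new step lifts these solutions to exact polynomial unitaries, in the spirit of strong approximation in the Eichler–Kneser theory of lattices.

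### Standard results used

- **Quillen–Suslin–Swan** [Sw]. Finitely generated projective modules over a Laurent polynomial ring over a field are free.
- **Bass** [Ba]. Over a commutative noetherian ring of dimension $e$, the group generated by elementary matrices is transitive on unimodular columns of any length at least $e+2$. A column is *unimodular* if its entries generate the unit ideal.
- **Bass–Heller–Swan** [Ba]. $K_1(R)=R^\times$.
- **Hurwitz–Radon** [Sh]. If $\ell\le2d$, there are real $2^d\times2^d$ matrices $K_1,\dots,K_\ell$ with $|\sum c_jK_js|^2=|c|^2|s|^2$ identically.
- **Matrix Fejér–Riesz** [Ro]. A positive matrix trigonometric polynomial of degree $N$ in one variable is $G^*G$ for a unique outer polynomial $G$ with $G(0)>0$, and $\deg G\le N$.

Section 5 also uses the Laurent splitting theorem of $L$-theory, stated there.

## 2. Preliminaries

Put $k=2^{d-1}$ and $\|\sum X_\alpha z^\alpha\|=\sum\|X_\alpha\|$. Strictly positive matrices are finite sums of Hermitian squares [Dr]. We need a bound on the number of squares that depends only on $d$.

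**Lemma 1.** Let $X=X^*\in M_j(R)$.

(a) If $\|X-I\|\le1/k$, then $X$ is a sum of $k$ terms $Y^*Y$ with $Y\in M_j(R)$.

(b) If $X>0$, then $X$ is a sum of $k+1$ such terms.

*Proof.* (a) Let $e=k(X-I)$ have exponents in $\Omega=[-N,N]^d$. For the $k$ sign vectors $\sigma$ with $\sigma_1=1$, let
$$B_\sigma=\{\alpha:0\le\sigma_i\alpha_i\le N\text{ for all }i\}.$$
From each pair $\pm\alpha\ne0$ in $\Omega$, assign one member to a box containing it.

For Hermitian $h$ with exponents in $\Omega$, let $L_\sigma h$ be the sum of the terms of $h$ assigned to $B_\sigma$. For one fixed $\sigma$, also include half the constant term. Then
$$\sum_\sigma(I+L_\sigma h)^*(I+L_\sigma h)=kI+h+Q(h),\qquad Q(h)=\sum_\sigma(L_\sigma h)^*L_\sigma h.$$

Since $B_\sigma-B_\sigma\subset\Omega$, the exponents of $Q(h)$ lie in $\Omega$. Since $\sum\|L_\sigma h\|=\|h\|/2$, we have $\|Q(h)\|\le\|h\|^2/4$. So $h\mapsto e-Q(h)$ preserves the finite-dimensional ball $\|h\|\le2$. At a Brouwer fixed point, the sum of squares equals $kX$.

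(b) Choose $\varepsilon>0$ with $X-\varepsilon I>0$. Its positive square root is smooth, so its Fourier series converges absolutely. For a long enough truncation $Y$, part (a) applies to $(X-Y^*Y)/\varepsilon$. ∎

A *form* is an invertible Hermitian matrix over $R$. Write $H\cong H'$ if $H=G^*H'G$ with $G$ invertible over $R$.

The module $PR^n$ of a strictly local projector is free. If the columns of $S$ are a basis, then $P=ST$ with $TS=I$. The Gram matrix $H=S^*S$ is a positive form, with inverse $TT^*$. Thus **$P$ has a compact Wannier basis exactly when $H\cong I$**. Every positive form arises in this way: write $H=S^*S$ by Lemma 1 and take $P=SH^{-1}S^*$.

We also use the Householder identity over the fraction field of $R$. If $\tau\neq0$ and $\zeta^*\zeta=\tau+\tau^*$, then
$$I-\zeta\zeta^*/\tau\quad\text{is unitary, with determinant }-\tau^*/\tau.\tag{1}$$

## 3. Proof of Theorem A for $d\ge3$

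Fix $m\ge r_d$ and put $\ell=d+3$. Then
$$2m\ge2k+\ell,\qquad m\ge k+3,\qquad m>\ell,\qquad\ell\le2d.$$

**Lemma 2.** Let $\tau=h+i$ with $h\in A$. Every $w\in R^m$ that is unimodular modulo $\tau$ is congruent modulo $\tau$ to a unit vector.

*Proof.* By Bass's theorem, it suffices to lift each elementary matrix over $R/(\tau)$ to $U_m(R)$. After permuting coordinates, consider $I+ce_2e_1^T$.

Since $\tau-\tau^*=2i$, we can choose $b\in R$ with
$$b\equiv c/2\pmod\tau,\qquad b\equiv0\pmod{(\tau^*)^2}.$$
Put $F=\tau\tau^*=1+h^2>0$. Then $\tau^2\mid b^*$ and $F^2\mid bb^*$.

Choose $\gamma\in A$ so close to $F^{-2}$ on $\mathbb T^d$ that $t=1-F^2\gamma$ satisfies $t^2(1+bb^*)<1$. The left side of the next equation is then a strictly positive element of $A$, so Lemma 1 gives
$$\frac{1-t^2(1+bb^*)}{F^2}=\sum_{j=1}^{k+1}y_j^*y_j.$$
Hence $u=(t,tb,Fy_1,\dots,Fy_{k+1},0,\dots,0)^T\in R^m$ is a unit vector.

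Modulo $\tau$ we have $u\equiv e_1+be_2$ and $u^*\equiv e_1^T$. Therefore
$$(I-2uu^*)(I-2e_1e_1^T)\equiv I+ce_2e_1^T,$$
and the left side lies in $U_m(R)$. ∎

**Lemma 3 (lifting).** For every $w\in R^m$ there is $V\in U_m(R)$ with
$$V\equiv I+iww^*\pmod{w^*w}.$$

*Proof.* Put $q=w^*w$ and $\tau=q/2+i$. Since $w^*w\equiv-2i\pmod\tau$, Lemma 2 gives $w=u+\tau\eta$, with $u$ a unit vector and $\eta\in R^m$. Set
$$C=I-ww^*/\tau,\qquad D=I-quu^*/\tau^*,\qquad V=DC.$$
The matrix $D$ multiplies $u$ by $-\tau/\tau^*$ and fixes $u^\perp$. By (1), $V$ is unitary with determinant $1$.

Now $Dw/\tau=-u/\tau^*+D\eta$. So $V=D-(Dw/\tau)w^*$ has entries in $R[1/\tau^*]$. Then $V=\operatorname{adj}(V^*)$ also has entries in $R[1/\tau]$. As $\tau$ and $\tau^*$ are comaximal, $V$ has entries in $R$.

Modulo $q$ we have $\tau\equiv i$ and $\tau^*\equiv-i$, which gives the congruence. ∎

**Lemma 4 (general position).** Let $f\in A$ with $f>0$. Suppose $x,y\in R^m$ are linearly independent at every point of $(\mathbb C^\times)^d$. For any $\lambda,\mu\in R$ there is $w\in R^m$ with
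$$w^*w\equiv0,\qquad x^*w\equiv\lambda,\qquad y^*w\equiv\mu\pmod f.$$

*Proof.* Identify $R^m$ with $A^{2m}$, so that $w^*w$ is the dot product $w\cdot w$.

Truncate the Fourier series of $2/f$ to get $g\in A$ with $\|fg-2\|\le1/k$. By Lemma 1(a), $fg-1=s\cdot s$ for some $s\in A^{2k}$. Using the Hurwitz–Radon matrices, define
$$\Theta:A^\ell\to A^{2m},\qquad\Theta c=\Big(c,\ \sum_jc_jK_js,\ 0\Big).$$
Then $\Theta c\cdot\Theta c=(c\cdot c)fg$. Moreover $\Theta(z)$ has rank $\ell$ at every $z\in(\mathbb C^\times)^d$.

Let $\Pi:A^{2m}\to A^4=R^2$ be the map $w\mapsto(x^*w,y^*w)$. By the Nullstellensatz, the matrix $(x\ y)$ has a left inverse over $R$. So $\Pi$ is surjective, and $\Pi(z)$ has rank $4$ everywhere.

We claim that, for some $O\in SO_{2m}(\mathbb R)$, the matrix $\Pi(z)O\Theta(z)$ has rank $4$ at every complex zero of $f$.

Let $W_z$ be the range of $\Theta(z)$ and $E_z$ the row space of $\Pi(z)$. The rank drops exactly when $O^T\xi\in W_z^\perp$ for some nonzero $\xi\in E_z$. Here $\perp$ refers to the bilinear dot product.

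Fix $z$ and $\xi$. The $SO_{2m}(\mathbb C)$-orbit of $\xi$ is $\{\eta\ne0:\eta\cdot\eta=\xi\cdot\xi\}$, which has dimension $2m-1$. The space $W_z^\perp$ has dimension $2m-\ell>m$, so the quadratic form does not vanish identically on it. It therefore meets the orbit in dimension at most $2m-\ell-1$. Thus the bad $O$ for this pair have codimension at least $\ell$.

The pairs $(z,[\xi])$ with $f(z)=0$ form a variety of dimension at most $(d-1)+3<\ell$. So all bad $O$ lie in a proper Zariski closed subset of $SO_{2m}(\mathbb C)$. The claim follows because $SO_{2m}(\mathbb R)$ is Zariski dense.

The $4\times4$ minors of $\Pi O\Theta$, together with $f$, now generate the unit ideal of $R$. Taking real parts, they generate the unit ideal of $A$. Hence $\Pi O\Theta$ is surjective modulo $f$, and we can take $w=O\Theta c$ for a suitable $c$. ∎

**Proof of Theorem A for $d\ge3$.** By induction on the number of columns, it suffices to treat a unit vector $v\in R^{m+1}$. Call a unit vector *standard* if it lies in the $U_{m+1}(R)$-orbit of $e_1$. A unit vector $v'$ with $v'_j=0$ is standard, because $I-(v'-e_j)(v'-e_j)^*$ maps $e_j$ to $v'$.

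*Step 1: a standard vector with the same first entry.* The map $z\mapsto[v(z)]$ from $(\mathbb C^\times)^d$ to $\mathbb P^m$ misses a point, since $d<m$. After a constant unitary change, we may assume $v=(a,x)$ with $x\in R^m$ nowhere zero on $(\mathbb C^\times)^d$. Put
$$\delta=x^*x=1-aa^*,\qquad p=1-a,\qquad f=pp^*.$$
Then $\delta>0$, so $|a|<1$ on the torus and $f>0$.

Choose $\varepsilon>0$ with $\delta-\varepsilon^2>0$. Lemma 1 gives
$$y=(\varepsilon,y_1,\dots,y_{k+1},0,\dots,0)^T\in R^m,\qquad y^*y=\delta.$$
Since $m\ge k+3$, the vector $v'=(a,y)$ has a zero entry and is standard.

For each $z$, the condition $gy(z)\in\mathbb Cx(z)$ has codimension $m-1>d$ in $g\in GL_m(\mathbb C)$. The group $U(m)$ is Zariski dense in $GL_m(\mathbb C)$. After applying a constant unitary to $y$, we may therefore assume that $x$ and $y$ are independent at every complex point. The vector $v'$ remains standard.

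*Step 2: move $x$ to $y$ modulo $f$.* All congruences in this step are modulo $f$. By Lemma 4, choose $w$ with
$$w^*w\equiv0,\qquad x^*w\equiv i,\qquad y^*w\equiv\delta-i-y^*x.$$
Put $x_1=x+w$ and $w_1=y-x_1$. Then $x_1^*x_1\equiv\delta$ and $y^*x_1\equiv\delta-i$. Hence $w_1^*w_1\equiv0$ and $w_1^*x_1\equiv-i$. It follows that
$$(I+iww^*)x\equiv x_1,\qquad(I+iw_1w_1^*)x_1\equiv y.$$
Lemma 3 lifts both matrices to $U_m(R)$. Applying the lifts to $x$, we may assume $x\equiv y$.

*Step 3: cancel the poles.* Put $\zeta=e_1-v$ and $\zeta'=e_1-v'$. Both have squared length $p+p^*$. By (1), the matrices
$$\rho=I-\zeta\zeta^*/p^*,\qquad\rho'=I-\zeta'\zeta'^*/p^*$$
are unitary, and they send $e_1$ to $v$ and $v'$ respectively.

Since $\zeta\equiv\zeta'\pmod{pp^*}$, the entries of $\rho-\rho'$ lie in $pR$. The entries of $\rho'^*$ lie in $p^{-1}R$. Therefore
$$\rho\rho'^*=I+(\rho-\rho')\rho'^*\in U_{m+1}(R).$$
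This matrix sends $v'$ to $v$, so $v$ is standard. ∎

## 4. Two variables, and wavelets

**Proof of Theorem B.** Let $\mathbb F\in\{\mathbb R,\mathbb C\}$ be the coefficient field. The determinant of $H$ is a positive unit, hence constant. In one variable the outer factor therefore has constant determinant. By uniqueness it is real when $H$ is. This proves the case $d=1$.

Now let the variables be $z,w$, and let $r\ge2$. By the one-variable case we may assume $H(z,1)=I$.

*Step 1: a rational solution.* For $|z|=1$, let $G_z(w)$ be the outer factor of $H(z,\cdot)$. Its determinant is constant in $w$. So
$$X_z(w)=G_z(w)^{-1}(G_z(0)^*)^{-1}$$
is a polynomial in $w$, of degree at most some $L$ independent of $z$.

The product $H(z,\cdot)X_z$ has constant term $I$ and no positive powers of $w$. Writing $H=\sum H_a(z)w^a$, the coefficients of $X_z$ therefore solve
$$\sum_{b=0}^LH_{a-b}(z)X_{z,b}=\delta_{a0}I\qquad(0\le a\le L).$$
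This block Toeplitz system is positive definite for $|z|=1$. By Cramer's rule, $X_z$ is rational in $z$ over $\mathbb F$, with no poles on the circle.

Put $Y=X_z(w)X_z(1)^{-1}=G_z(w)^{-1}G_z(1)$. Then
$$Y\in SL_r(\mathbb F(z)[w^{\pm1}]),\qquad Y^*HY=I,\tag{2}$$
and $Y$ has no poles on $|z|=1$.

*Step 2: approximation.* Let $\pi\ne z$ be a monic irreducible factor of a denominator of $Y$. Its roots have a common modulus different from $1$, so $\pi$ and $\pi^*$ are coprime. Give $\mathbb F(z)[w^{\pm1}]$ the valuation $\nu$ equal to the least $\pi$-adic valuation of a coefficient. Let
$$\Gamma=\{U\in SL_r(\mathbb F[z^{\pm1},(\pi\pi^*)^{-1},w^{\pm1}]):U^*U=I\}.$$
We claim that $\Gamma$ is $\nu$-dense in $SL_r(\mathbb F(z)[w^{\pm1}])$.

In its first $2\times2$ block, $\Gamma$ contains the one-parameter groups
$$\begin{pmatrix}\cos t&b\sin t\\-b^*\sin t&\cos t\end{pmatrix},\qquad b=cz^j,\quad c\in\mathbb F,\quad|c|=1.$$
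Their generators span, over $\mathbb R$, all matrices $\left(\begin{smallmatrix}0&b\\-b^*&0\end{smallmatrix}\right)$ with $b\in\mathbb F[z^{\pm1}]$.

By the Chinese remainder theorem, these reduce modulo $\pi^N$ to all off-diagonal matrices. Off-diagonal matrices generate the Lie algebra of the connected real Lie group $SL_2(\mathbb F[z]/(\pi^N))$. So the one-parameter groups generate that group, for every $N$.

Thus the closure of $\Gamma$ contains $I+be_1e_2^T$ for all $b\in\mathbb F[z^{\pm1}]$. The closure is a group. It is normalized by permutation matrices and by $\operatorname{diag}((\pi/\pi^*)^aw^j,1,\dots,1)$ for $a,j\in\mathbb Z$. Sums of elements $b(\pi/\pi^*)^aw^j$ are $\nu$-dense, so the closure contains every elementary matrix. The claim follows because $\mathbb F(z)[w^{\pm1}]$ is Euclidean.

*Step 3: remove the poles.* Choose $U\in\Gamma$ so close to $Y^{-1}$ that $Z=YU$ has no pole at $\pi$. Then $Z$ also satisfies (2), so $Z^{-1}=Z^*H$ has no pole at $\pi^*$. Since $\det Z=1$, neither does $Z$.

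No new denominators other than powers of $z$ have appeared. After finitely many repetitions we obtain $Y\in SL_r(\mathbb F[z^{\pm1},w^{\pm1}])$ with $Y^*HY=I$. Take $G=Y^{-1}$. ∎

Theorem A for $d\le2$ follows by taking a compact Wannier basis of $I-SS^*$.

**Proof of the Corollary.** Let $(V_j)$ be the multiresolution analysis, and let $\gamma_1,\dots,\gamma_n$ represent $\mathbb Z^d/M\mathbb Z^d$. The integer translates of the functions $\sqrt n\,\varphi(M\cdot-\gamma_j)$ form an orthonormal basis of $V_1$. This identifies $V_1$ with $L^2(\mathbb T^d)^n$, and translations become multiplication by monomials.

By compact support, $\varphi$ corresponds to some $v\in R^n$. Orthonormality of its translates gives $v^*v=1$. Complete $v$ by Theorem A. The translates of the other $n-1$ columns form an orthonormal basis of $V_1\ominus V_0$. ∎

## 5. The stable obstruction

Write $K^*(\mathbb T^d)=\bigoplus_p\Lambda^p$. This is the exterior algebra over $\mathbb Z$ on the classes $\theta_j=[z_j]\in K^1$. Put
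$$\mathcal D=\Lambda^1\oplus\bigoplus_{q\ge1}2^{q-1}\Lambda^{2q+1},\qquad\text{so that}\quad K^1(\mathbb T^d)/\mathcal D\cong\mathcal G_d.$$
The powers of two come from the known difference between $L$-theory and topological $K$-theory at the prime $2$; compare [LN].

### 5.1 The Witt ring

Let $W_d$ be the Witt ring of forms over $R$: the Grothendieck ring of forms modulo the forms $I_j\oplus-I_j$. Recall that $X\oplus-X\cong I\oplus-I$ for every form $X$. The positive and negative eigenbundles define a ring homomorphism
$$\sigma:W_d\to K^0(\mathbb T^d),\qquad\sigma(X)=[E_+(X)]-[E_-(X)].$$

The Laurent splitting theorem of Novikov and Ranicki [Ra, MR] states that, for a ring with involution $B$ containing $1/2$,
$$L_n^h(B[z^{\pm1}])=L_n^h(B)\oplus t\cdot L_{n-1}^p(B).$$
Here $t$ is the degree-one class of the circle, and multiplication by $t$ is injective.

For our rings the decorations $h$ and $p$ agree, because projective modules are free. Also $L_*(\mathbb C)=\mathbb Z[b^{\pm1}]$ with $b$ of degree $2$. Put $\omega=b^{-1}t_1t_2\in W_2$. Iterating the theorem shows that $W_d=L_0(R)$ is free abelian on the products
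$$\omega(z_{i_1},z_{i_2})\cdots\omega(z_{i_{2q-1}},z_{i_{2q}}),\qquad i_1<\dots<i_{2q},\quad q\ge0.\tag{3}$$
The class $\omega$ has signature zero, since evaluation at a point of the torus sends $t_j$ into $L_1(\mathbb C)=0$.

Writing $\operatorname{Im}s=(s-s^{-1})/2i$, define
$$\beta(s,w)=\begin{pmatrix}\operatorname{Im}s&c\\c^*&\operatorname{Im}w\end{pmatrix},\qquad c=\frac{1+s+w-sw}2.$$
One computes $cc^*=1+\operatorname{Im}s\operatorname{Im}w$. So $\det\beta=-1$, and $\beta$ is a form of signature zero.

**Lemma 5.** We have $\sigma(\beta)=\pm2\theta_1\theta_2$. The map $\sigma$ is injective, with image $\bigoplus_q2^q\Lambda^{2q}$.

*Proof.* The normalized traceless part of $\beta$ is a map $\mathbb T^2\to S^2$. The only preimage of $\operatorname{diag}(1,-1)$ is $(i,-i)$. There the angular derivatives of $c$ are $-(1+i)/2$ and $(1-i)/2$, which are independent over $\mathbb R$. So $E_+(\beta)$ has Chern number $\pm1$. This gives the first assertion.

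By (3), $\beta$ is an integer multiple of $\omega$. Also $\sigma(\omega)\in2\Lambda^2$, since the signature is zero and $E_+\oplus E_-$ is trivial. Hence $\beta=\pm\omega$. Now apply $\sigma$ to the basis (3). ∎

### 5.2 Corners of isometries

Let $J=I_N\oplus-I_j$. The lower right $j\times j$ corner $\eta$ of a matrix in $U(N,j)$ satisfies $\eta^*\eta\ge I$. So a continuous map $\Phi:\mathbb T^d\to U(N,j)$ has a class
$$\kappa(\Phi)=[\eta]\in K^1(\mathbb T^d).$$
Since $U(N,j)$ deformation retracts onto $U(N)\times U(j)$, the class $\kappa$ is additive under products and direct sums.

**Lemma 6.** As $N$ and $j$ vary, the classes $\kappa(\Phi)$ with $\Phi$ over $R$ and $\Phi^*J\Phi=J$ form exactly the subgroup $\mathcal D$.

*Proof.* They form a subgroup by additivity.

*Every class in $\mathcal D$ occurs.* For a form $X$, consider the isometry $\Phi=z_lI\oplus I$ of $X\oplus-X\cong J$. It preserves the maximal negative subbundle $E_-(X)\oplus E_+(X)$. Such a subbundle is the graph of a strict contraction, so a continuous map into $U(N,j)$ carries $0\oplus\mathbb C^j$ onto it. Conjugating by this map gives
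$$\kappa(\Phi)=[E_-(X)]\theta_l.$$

Taking $X=-1$ gives $\theta_l$. If $X$ is a tensor product of $q\ge1$ copies of $\beta$ in distinct variables, then
$$[E_-(X)]=2^{q-1}(1\pm\theta_{i_1}\cdots\theta_{i_{2q}}).$$
The resulting classes generate $\mathcal D$.

*No other class occurs.* We first show that, for a continuous unitary matrix function $u$,
$$\sigma(\beta(u,w))=\pm2[u]\theta_w,\tag{4}$$
with a fixed sign. Here $u$ is substituted for $s$.

As $K^*(\mathbb T^{d+1})$ is torsion free, it suffices to prove (4) rationally for the identity map of $U(N)$. The Weyl map $U(N)/\mathbb T^N\times\mathbb T^N\to U(N)$ has nonzero degree, so pullback along it is rationally injective. After pullback, $u$ acts by scalars $s_a$ on line bundles $L_a$. By Lemma 5, both sides of (4) become $\pm2\sum_a[L_a][s_a]\theta_w$.

Now let $\Phi$ be a polynomial isometry of $J$. Write $\beta(s,w)=\sum_a\beta_a(w)s^a$ and put
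$$X=\sum_a\beta_a(w)\otimes J\Phi^a.$$
This matrix is Hermitian because $\Phi^*J=J\Phi^{-1}$, and invertible because $\beta$ is. So it is a form in $d+1$ variables.

Deform $\Phi$ within $U(N,j)$ to $u_+\oplus u_-$, with both blocks unitary. This deforms $X$ through invertible Hermitian matrices to $\beta(u_+,w)\oplus-\beta(u_-,w)$. By (4),
$$\sigma(X)=\pm2([u_+]-[u_-])\theta_w=\pm2([\Phi]-2\kappa(\Phi))\theta_w.$$

By Bass–Heller–Swan, $[\Phi]=[\det\Phi]\in\Lambda^1$. Let $\kappa_{2q+1}$ be the component of $\kappa(\Phi)$ in $\Lambda^{2q+1}$, with $q\ge1$. Lemma 5 shows that $4\kappa_{2q+1}\theta_w$ is divisible by $2^{q+1}$. Thus $\kappa(\Phi)\in\mathcal D$. ∎

### 5.3 From homotopies to polynomial isometries

Write $\langle X,Y\rangle=X^*JY$. A *frame* is a matrix $X$ with $j$ columns and $\langle X,X\rangle=-I$. We may enlarge $N$ by adding positive coordinates, padding existing frames with zeros.

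**Lemma 7.** Suppose two polynomial frames are homotopic through continuous frames on $\mathbb T^d$. After enlarging $N$, a polynomial isometry of $J$ carries one to the other.

*Proof.* We use two observations.

(i) If $Y_0$ is polynomial and $\langle Y_0,Y_0\rangle<-I$, then Lemma 1 completes $Y_0$ to a polynomial frame using new positive coordinates.

(ii) If polynomial frames $F,Y$ satisfy $\langle F,Y\rangle=-2I$, then $D=F-Y$ has $\langle D,D\rangle=2I$. The reflection $\xi\mapsto\xi-D\langle D,\xi\rangle$ is a polynomial isometry taking $F$ to $Y$.

Put $\varepsilon=1/10$. Choose frames $X_0,\dots,X_l$ along the homotopy, with $l\ge2$ and the given endpoints, such that
$$\|\langle X_{a+1},X_a\rangle+I\|_\infty\le\varepsilon^2.$$
Set $Z_0=X_0$ and $Z_l=X_l$. For $0<a<l$, take a polynomial $Z_a$ close to $(1+\varepsilon^2)X_a$. With close enough approximations,
$$\langle Z_a,Z_a\rangle<-(1+\varepsilon^2)I\quad(0<a<l),\qquad\|\langle Z_{a+1},Z_a\rangle+I\|_\infty\le4\varepsilon^2\quad(0\le a<l).$$

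For each $0<a<l$, append a block $\varepsilon I$ to $Z_a$ and complete the result to a frame $F_a$ by (i). Use separate new coordinates for each $a$. Put $F_0=X_0$ and $F_l=X_l$.

Name two consecutive frames $F,F'$ so that $F'$ has an appended block $\varepsilon I$. Let $E$ be the matrix equal to $I$ in that block and zero elsewhere. Then
$$\langle E,E\rangle=I,\qquad\langle F,E\rangle=0,\qquad\langle F',E\rangle=\varepsilon I.$$
Put $\Delta=\langle F',F\rangle+I$ and $Y_0=2F-2\varepsilon^{-1}E\Delta$. Then
$$\langle F,Y_0\rangle=\langle F',Y_0\rangle=-2I,\qquad\langle Y_0,Y_0\rangle\le(-4+64\varepsilon^2)I<-I.$$
Complete $Y_0$ to a frame $Y$ by (i). By (ii), polynomial isometries take $F$ to $Y$ and $Y$ to $F'$. Compose these along the chain. ∎

### 5.4 Proof of Theorem C

Let $P$ have rank $r$ and Gram form $H$. Since $\sigma(H)=r$, Lemma 5 gives $[H]=[I_r]$ in $W_d$. So for some $a,j$ there is a polynomial isometry
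$$\Phi:H\oplus I_a\oplus-I_j\longrightarrow I_{r+a}\oplus-I_j.\tag{5}$$

Precomposing with $H^{-1/2}\oplus I$ gives a continuous map into $U(r+a,j)$ with the same corner. Hence $\kappa(\Phi)$ is defined. Set
$$\iota(P)=\kappa(\Phi)\bmod\mathcal D.$$
After padding with identities, two choices of $\Phi$ differ by a polynomial isometry of the target. So $\iota$ is well defined by Lemma 6. It is additive, and it does not depend on the basis defining $H$.

**Part 1.** By uniform approximation, any class in $K^1(\mathbb T^d)$ is represented by a matrix $\eta\in M_j(R)$ that is invertible on the torus. Rescale so that $\eta^*\eta>I$, and write $\eta^*\eta-I=B^*B$ by Lemma 1.

Then $X=\binom B\eta$ is a frame. Its orthogonal complement is a direct summand, hence free. The Gram matrix $H$ of this complement is invertible, and it is positive by Sylvester's law of inertia. A basis of the complement, followed by $X$, gives an isometry (5) with corner $\eta$. By Section 2, $H$ is the Gram form of a strictly local projector.

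**Part 2.** If $H\oplus I_a\cong I$, take $j=0$ in (5) to get $\iota(P)=0$.

Conversely, suppose $\iota(P)=0$. By Lemma 6, we can add a direct summand to $\Phi$ so that $\kappa(\Phi)=0$. After increasing $j$, its corner is null-homotopic in $GL_j(\mathbb C)$.

The map
$$\binom B\eta\longmapsto\big(B,\ \eta(I+B^*B)^{-1/2}\big)$$
identifies the space of constant frames with $\mathbb C^{N\times j}\times U(j)$. So the last $j$ columns of $\Phi$ are homotopic through frames to $\binom0I$. By Lemma 7, the two orthogonal complements become isometric after adding positive coordinates. That is, $H\oplus I_{a'}\cong I$ for some $a'$.

**Part 3.** Suppose $H\oplus I_a\cong I_{r+a}$ and $r\ge r_d$. The summand $I_a$ gives $a$ orthonormal columns in $R^{r+a}$ whose complement has Gram form $H$. Theorem A completes these columns, so $H\cong I_r$. Together with Part 2, this proves the claim. ∎

**An explicit example.** Let $d=5$, and let $\Gamma_1,\dots,\Gamma_5$ be anticommuting Hermitian $4\times4$ involutions. Put
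$$\eta=\sum_a(\operatorname{Im}z_a)\Gamma_a+i\Big(4-\sum_a\operatorname{Re}z_a\Big)I_4.$$
Then
$$\eta^*\eta=\Big(1+\tfrac12\sum_{a<b}|1-z_a|^2|1-z_b|^2\Big)I_4.$$
After normalization, $\eta$ is a map $\mathbb T^5\to S^5$ of degree $\pm1$ followed by the Bott generator of $\pi_5(U)$. So $[\eta]$ generates $\Lambda^5$.

Stack the ten blocks $(1-z_a)(1-z_b)I_4/\sqrt2$ to form $B$. The orthogonal complement of $\binom B\eta$ in $I_{40}\oplus-I_4$ is a positive form of rank $40$ with $\iota\ne0$. The corresponding strictly local projector has a topologically trivial Bloch bundle. Yet it has no compact Wannier basis, however many trivial bands are added.
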